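# Fully Dynamic Min-Cut of Arbitrary Size in Polylogarithmic Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized fully dynamic algorithm that maintains an exact minimum cut of an unweighted multigraph in polylogarithmic worst-case time per update. The size of the cut is unrestricted, and the algorithm works against an adaptive adversary. The best previous update times for unrestricted cut size were $\tilde O(n^{12/13})$ for simple graphs and $\tilde O(n^{3/2})$ for multigraphs [Kenneth-Mordoch and Krauthgamer, 2026].

## 1 Introduction

In the fully dynamic minimum cut problem, edges are inserted into and deleted from an undirected graph on $n$ vertices. After each update, the algorithm must report the edge connectivity $\lambda$, the smallest number of edges whose removal disconnects the graph. Time bounds below are worst-case unless we call them amortized.

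Polylogarithmic update time has been known for the two smallest cases, testing whether $\lambda\ge1$ and whether $\lambda\ge2$. Holm, de Lichtenberg and Thorup [HLT01] solved both deterministically in amortized polylogarithmic time. Randomized worst-case bounds are due to Kapron, King and Mountjoy [KKM13] for connectivity, and to Meierhans, Probst Gutenberg and Yeh [MPY26] for 2-edge connectivity.

For larger cuts, Thorup [Tho07] obtained $\tilde O(\sqrt n)$ update time when $\lambda$ is polylogarithmic. De Vos and Christiansen [dVC25] obtained $\tilde O(c^{5.5}\sqrt n)$ when $\lambda\le c$. Jin, Sun and Thorup [JST24] reached deterministic $n^{o(1)}$ update time for $\lambda=(\log n)^{o(1)}$. El-Hayek, Henzinger and Li [EHL26] extended this range to $\lambda\le 2^{\log^{3/4-\varepsilon}n}$, with amortized time.

Without a bound on $\lambda$, the known exact algorithms are much slower. Goranci et al. [GHN+23] achieved $\tilde O(n)$ update time for simple graphs. Kenneth-Mordoch and Krauthgamer [KK26] recently improved this to $\tilde O(n^{12/13})$, and gave $\tilde O(n^{3/2})$ for multigraphs. Subpolynomial time for every $\lambda$ was known if there are no deletions [GHT18], or if approximation is allowed. A $\sqrt{2+o(1)}$-approximation takes amortized polylogarithmic time [TK00], and a $(1+o(1))$-approximation takes amortized $n^{o(1)}$ time [EHL25].

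The question behind this line of work is whether an exact minimum cut can be maintained about as fast as connectivity. We show that it can.

**Theorem 1.1.** *There is a Monte Carlo algorithm that maintains the edge connectivity $\lambda$ of an $n$-vertex unweighted multigraph in $\mathrm{polylog}(n)$ worst-case time per edge insertion or deletion. It starts from the edgeless graph, after $\tilde O(n)$ initialization time, and supports polynomially many updates.*

*It also maintains a minimum cut. It returns the side of a given vertex in $\mathrm{polylog}(n)$ time, and lists the edges of the cut in $\tilde O(\lambda+1)$ time. With high probability all outputs are correct, even if the updates depend on earlier outputs.*

Unlike the algorithms of [JST24, EHL26], ours is randomized. The exponent of the logarithm is large, and we have not tried to reduce it. Replacing a weighted edge by parallel edges gives the following.

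**Corollary 1.2.** *For integer edge weights at most $W\le\mathrm{poly}(n)$, an exact minimum cut can be maintained in $\tilde O(W)$ worst-case time per update.*

Appendix B shows that the bound in Corollary 1.2 cannot be improved to $W^{1-\varepsilon}n^{o(1)}$ unless Orthogonal Vectors has a truly subquadratic algorithm.

### 1.1 Techniques

We run separate instances for every power of two $k$. The instances of scale $k$ are responsible for the times at which $k\le\lambda<2k$.

#### 1.1.1 Locating Cuts by Sampling

A sample of the edges at rate about $1/k$ cannot distinguish a cut of size $\lambda$ from one of size $\lambda+1$. However, it changes only about once in $k$ updates. We use samples to choose an implicit family of candidate cuts, and we count the edges of these candidates exactly in the whole graph. An ordinary update must then take $\tilde O(1)$ time, but a change of the family may take $\tilde O(k)$ time.

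As in [Kar00, TK00], a tree packing of a sample provides a spanning tree that crosses the minimum cut at most twice. The minimum cut is then the symmetric difference of at most two fundamental cuts of the tree. The difficulty is that those fundamental cuts may have far more than $k$ edges, and that replacing one tree edge may change almost all of them.

#### 1.1.2 Strand Decomposition

Our first contribution is a way to organize the cuts of size one and two in a dynamic graph. We partition the edges into *strands*. A strand is a sequence of edges in which every two members form a cut. The vertex sets between consecutive edges are its *beads*. Every vertex lies in $O(\log n)$ beads, and an update changes only $\tilde O(1)$ beads. The construction adds a third step, contracting the edges outside a spanning tree, to the rake and compress steps of Miller and Reif [MR85].

We apply the decomposition twice. The first application, to the tree together with a sample, gives a new tree in which both fundamental cuts have size $\tilde O(k)$. A sparser sample therefore misses both cuts with constant probability. They are then bridges in the union of the new tree and that sample, and the second application represents each of them as a prefix of a strand.

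#### 1.1.3 Minimum Cut Data Structure

We store strands in balanced trees and group the candidates into *cells*. Within a cell, the cut sizes form a Monge matrix, as in the static algorithms of [MN20, GMW21]. Since an update has unit weight, the minimum of such a matrix can be maintained through a minimum-weight basis of a scheduling matroid. This step is closely related to retroactive priority queues [DIL07] and to dynamic convex matching [BGHK07].

#### 1.1.4 Fully Dynamic Algorithm

Every union of consecutive beads has only $\tilde O(k)$ boundary edges in the input graph. When strands are rearranged, we temporarily delete the boundary edges of the pieces that move. Moving an isolated piece changes none of the values stored inside it, so these values are kept. We then reinsert the edges.

This gives $\tilde O(1)$ expected time for each update, and the buffering technique of Bernstein, Forster and Henzinger [BFH19] makes the bound worst-case. To handle an adaptive adversary we always output a canonical minimum cut, following an idea of Kenneth-Mordoch [Ken26].

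## 2 Preliminaries

**Multigraphs.** The input graph is $G$, on the vertex set $V=\{1,\dots,n\}$. Each inserted edge receives a new identifier. Let $N=\mathrm{poly}(n)$ bound $n$ plus the number of updates. The notation $\tilde O$ hides powers of $\log N$. "With high probability" (w.h.p.) means with probability $1-N^{-a}$ for any desired constant $a$, and $\gamma$ denotes a sufficiently large constant. Until the end of Section 6, the update sequence is fixed in advance.

A *sample of rate $p$* contains each edge of $G$ independently with probability $p$. The coin is tossed when the edge is inserted. We write $T+X$ for the union of two graphs on $V$, where a common edge gives two parallel edges. Contraction keeps loops and parallel edges, and a loop adds two to the degree. A *half-edge* is an edge together with one of its ends.

**Notations.** Fix a root $\rho\in V$. A *side* is a nonempty subset of $V\setminus\{\rho\}$. We write $\partial_U(S)$ for the set of edges of a graph $U$ that leave $S$, and $d_U(S)=|\partial_U(S)|$. Note that $\partial_U(S\triangle S')=\partial_U(S)\triangle\partial_U(S')$. For an edge $e$ of a spanning tree $T$, let $T_e$ be the side with $\partial_T(T_e)=\{e\}$. Every side $S$ is the symmetric difference of the sets $T_e$ over $e\in\partial_T(S)$.

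**Canonical Minimum Cut.** The *key* of a side $S$ is $(d_G(S),-|S|,\min S)$, and keys are compared lexicographically. Let $S^*$ be the side with the smallest key. It is unique. Indeed, two such sides share a vertex, so by submodularity their union is also a side of a minimum cut. Both have maximum cardinality, so they coincide.

**Arrays.** Integer arrays are stored in persistent balanced trees. In $\tilde O(1)$ time we can copy, reverse, split or concatenate arrays, add a number to a range, and find the minimum of a range together with its first and last position.

**Known Results.** We use the following three theorems.

**Theorem 2.1** ([MPY26, Theorem 1.1]). *A minimum spanning forest of a fully dynamic graph can be maintained w.h.p. in $\tilde O(1)$ worst-case time per update.*

Among parallel edges, only the lightest is passed to this algorithm. We always break ties by identifiers, so the forest is unique and does not depend on the algorithm's coins.

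**Theorem 2.2** ([Kar99]). *Let $H$ be a sample of rate $p$ with $p\lambda\ge\gamma\log N$. Then w.h.p. $0.9\,p\,d_G(S)\le d_H(S)\le1.1\,p\,d_G(S)$ for every side $S$.*

**Theorem 2.3** ([NW61, Tut61]). *Every $2r$-edge-connected multigraph has $r$ edge-disjoint spanning trees.*

## 3 Review: Tree Packings and Cut Sketches

This section states standard tools in the form we need. Appendix A contains the proofs. A *tree on $V$* is a spanning tree whose edges need not belong to $G$. The first tool is the greedy tree packing of [TK00, Tho07].

**Lemma 3.1.** *Let $H$ be a sample of rate $\min\{1,\gamma\log N/k\}$. One can maintain $O(\log^2N)$ trees on $V$, determined by $H$, with $\tilde O(1)$ time and edge changes per update of $H$. At any time with $k\le\lambda<2k$, w.h.p. one of these trees $T$ has $d_T(S^*)\le2$.*

The second tool uses the sketches of [AGM12, KKM13].

**Lemma 3.2.** *Let $F$ be a dynamic tree on $V$ and let $K$ be a parameter. There is a data structure that handles an update of $G$ in $\tilde O(1)$ time and the replacement of an edge of $F$ in $\tilde O(K)$ time. For edgeless $G$, it is initialized in $\tilde O(n)$ time. For sides $Y$ with $d_F(Y)=O(1)$, specified by $\partial_F(Y)$, it supports:*

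1. *membership, containment and disjointness tests, and computing $|Y|$ and $\min Y$, in $\tilde O(1)$ time;*
2. *listing $\partial_G(Y)$ w.h.p. in $\tilde O(K)$ time, provided that $d_G(Y)\le K$.*

**Lemma 3.3.** *Let $X$ be a sample of rate $p$, and let $T$ be a tree on $V$ that is independent of $X$. Then w.h.p. every side $Y$ with $d_{T+X}(Y)\le2$ has $d_G(Y)\le\gamma\log N/p$.*

## 4 Strand Decomposition

In this section, $U$ is a dynamic multigraph on $V$ that is always connected and has at most $3N$ edges.

### 4.1 Strands and Beads

**Definition 4.1.** A *strand decomposition* of $U$ with $L$ levels consists of edge sets $E(U)=E_0\supseteq E_1\supseteq\dots\supseteq E_L=\emptyset$ and the following data. Let $\hat U_i$ be $U$ with all edges outside $E_i$ contracted. Its nodes are regarded as subsets of $V$.

The set $E_i\setminus E_{i+1}$ is partitioned into paths of $\hat U_i$, called the *strands* of level $i$. The two end nodes of a strand may coincide. Its inner nodes have degree two in $\hat U_i$ and avoid $\rho$. Each level is of one of two kinds.

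- *Pendant:* every strand of the level has an end node of degree one that avoids $\rho$.
- *Cyclic:* a spanning tree $F_i$ of $U$ is given that omits an edge of every strand of the level.

The *beads* of a strand are its inner nodes and, if it is pendant, its end node of degree one. An *interval* is a nonempty union of consecutive beads of a strand. The *body* of a strand is the union of all its beads.

**Lemma 4.2.** *Every strand decomposition has the following properties.*

1. *Every interval $Y$ is a side with $d_U(Y)\le2$. The interval between two edges $e\ne f$ of a strand has boundary $\{e,f\}$.*
2. *The bodies of two strands are disjoint, or one lies inside a bead of the other. Every vertex lies in at most $L$ bodies.*
3. *An edge is a bridge if and only if its strand is pendant. In that case, the side it cuts off is the interval from the degree-one end up to that edge.*

*Proof.* Property 1 is immediate.

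All edges of $\hat U_i$ at a bead of level $i$ belong to its strand, so strands of the same level have disjoint bodies. The body of a strand of level $i$ lies inside one node of $\hat U_j$ for each $j>i$. This gives Property 2.

The claims in Property 3 are clear for pendant strands. A cyclic strand has an edge $q$ outside a spanning tree, so $q$ lies on a cycle. For every other edge $e$ of the strand, $\{e,q\}$ is the boundary of a side, so that cycle also contains $e$. ∎

The *name* of a bead is the set of the one or two half-edges of its strand that lie in it. Two beads are consecutive exactly when their names contain the two halves of one edge. If a name is present both before and after an update of $U$, it denotes the same vertex set. This is because the two sets avoid $\rho$ and have the same boundary in the smaller of the two graphs, which is connected.

**Theorem 4.3.** *A strand decomposition of $U$ with $L=O(\log N)$ levels can be initialized in $\tilde O(|E(U)|)$ time and maintained in $\tilde O(1)$ worst-case time per update. The kind of each level is fixed, and at least one level is cyclic.*

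*Each update creates or destroys $\tilde O(1)$ beads and changes $\tilde O(1)$ edges of the trees $F_i$, and these changes are reported. Given a vertex $v$, one can find in $\tilde O(1)$ time $O(L)$ edges whose strands include all strands with $v$ in their body. Apart from its use of Theorem 2.1, the algorithm is deterministic.*

### 4.2 Labels and Their Update Algorithm

Let $L=3(\lfloor\log_{3/2}(3N)\rfloor+1)$. Every edge $e$ has a label $\ell(e)\in\{0,\dots,L\}$. Put
$$R_i=\{e:\ell(e)\ge i\},\qquad D_i=\{e:\ell(e)=i\},$$
and let $U_i$ be $U$ with all edges outside $R_i$ contracted.

A node of $U_i$ that avoids $\rho$ is a *tip* if it has degree one, and a *joint* if it has degree two. A *thread* is a maximal path whose inner nodes are joints; its ends may coincide. Since $U_i$ is connected and the node containing $\rho$ is not a joint, the threads partition $R_i$.

For every multiple $h<L$ of three, we maintain four invariants.

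- **(I1)** Every thread of $U_h$ contains an edge of $R_{h+1}$.
- **(I2)** Every edge of $D_{h+1}$ is incident with a tip of $U_{h+1}$.
- **(I3)** $U-D_{h+2}$ is connected. Equivalently, $U_{h+2}-D_{h+2}$ is connected.
- **(I4)** $|R_{h+3}|\le(2/3)^{h/3+1}\cdot3N$.

By (I4), $R_L=\emptyset$. The next two lemmas show how to restore (I4) one edge at a time.

**Lemma 4.4.** *Suppose that (I1)–(I3) hold and $|R_{h+3}|>\frac23|R_h|$. Then some $z\in R_{h+3}$ satisfies one of the following conditions.*

- **(L1)** *The thread of $z$ in $U_h$ contains another edge of $R_{h+1}$.*
- **(L2)** *$z$ is incident with a tip of $U_{h+1}$.*
- **(L3)** *$U-D_{h+2}-z$ is connected.*

*Proof.* Suppose not. By (I1), $U_{h+1}$ arises from $U_h$ by shortening every thread to its edges in $R_{h+1}$, and no thread vanishes. Since (L1) fails, every $z\in R_{h+3}$ is a whole thread of $U_{h+1}$. Since (L2) fails, each end of $z$ contains $\rho$ or has degree at least three. There are at most $1+\frac23|R_{h+1}|$ such nodes.

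Since (L3) fails, all edges of $R_{h+3}$ are bridges of $U-D_{h+2}$. They remain bridges when the edges outside $R_{h+1}$ are contracted, so they form a forest in $U_{h+1}$. Hence $|R_{h+3}|\le\frac23|R_{h+1}|\le\frac23|R_h|$, a contradiction. ∎

**Lemma 4.5 (Lowering).** *Given $z$ as in Lemma 4.4, one can change at most two labels so that (I1)–(I3) still hold, $|R_{h+3}|$ decreases by one, and no $|R_i|$ increases.*

*Proof.* Call a multiple $i$ of three *critical* if $h+3\le i<\ell(z)$, the thread of $z$ in $U_i$ has at least two edges, and $z$ is its only edge in $R_{i+1}$.

If there is a critical level, take the smallest one, $i$. Choose another edge $z'$ of this thread, so that $\ell(z')=i$, and exchange the labels of $z$ and $z'$. The sets $R_0,\dots,R_i$ do not change, and the thread still has exactly one edge in $R_{i+1}$. Therefore $U_{i+1},\dots,U_L$ change only by isomorphisms that rename $z$ as $z'$ and respect the labels and the root. The invariants, the sizes of all sets $R_j$, and the condition satisfied by $z$ are preserved. Now $\ell(z)=i\ge h+3$ and no level is critical.

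So assume that no level is critical. Give $z$ the label $g=h$, $h+1$ or $h+2$, according to whether it satisfies (L1), (L2) or (L3). The graphs $U_0,\dots,U_g$ do not change, and the condition says precisely that $z$ may be added to $D_g$.

At each higher level $i$ at which $z$ was present, $U_i$ is replaced by $U_i/z$, and $D_i$ does not grow. This preserves (I3). It preserves (I2), because the tip of another edge is not incident with $z$. For (I1), each thread avoiding $z$ remains within one thread, and so does the rest of the thread of $z$. As $i$ is not critical, that rest is empty or contains an edge of $R_{i+1}$. ∎

To *touch* an edge $z=uv$, we make two changes together:

- We give label $L$ to every edge that is currently incident, in some $U_i$, with a joint or tip containing $u$ or $v$.
- We insert $z$ with label $L$, or relabel $z$ with $L$, or delete $z$.

A touch changes $O(L)$ labels.

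**Lemma 4.6 (Touching).** *A touch preserves (I1) and (I2), and adds no edge to any $D_i$ with $i<L$.*

*Proof.* The last claim is clear. Fix $i<L$, and call the old nodes of $U_i$ that contain $u$ or $v$ *exposed*.

Suppose an edge $y\ne z$ enters $R_i$. Its old label was less than $i$, and at some level no greater than that label it was incident with a node containing $u$ or $v$. Hence $y$ lay inside an exposed node. It follows that every unexposed node keeps its vertex set and its incident edges.

Let $e$ still have label $i$. Then $e$ was not incident with an exposed tip, which gives (I2). For (I1), walk from $e$ along its old thread towards an edge of $R_{i+1}$. Passing only through unexposed joints, we reach either that edge or an edge incident with an exposed joint. The latter now has label $L$. In both cases the new thread of $e$ meets $R_{i+1}$. ∎

**Algorithm 1: Insert or delete an edge $z$ of $U$.**

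1. Touch $z$.
2. For each $h$ at which (I3) fails, touch an edge of $D_{h+2}$ that joins the two components of $U-D_{h+2}$, relabeling it with $L$.
3. For $h=0,3,\dots,L-3$: while (I4) fails at $h$, apply Lemmas 4.4 and 4.5.

The edge in Step 2 exists because $U$ is connected. After Step 2, (I1)–(I3) hold and each $R_i$ has grown by $O(L^2)$ edges. When Step 3 reaches $h$, we have $|R_h|\le(2/3)^{h/3}\cdot3N$, so Lemma 4.4 applies. Thus all invariants are restored with $O(L^3)$ label changes.

To initialize, give every edge label $L$ and run Step 3. This makes at most $|E(U)|$ lowerings for each $h$.

**Implementation.** We show that each label change, insertion or deletion takes $\tilde O(1)$ time.

For each $i$, keep a spanning forest of $U-R_i$ by Theorem 2.1. Store it in Euler tour trees, with the half-edges of $R_i$ attached to their vertices. This gives the node of $U_i$ containing a vertex, its degree, and access to its half-edges. A change to one edge affects only the nodes at its ends. So, identifying joints and tips by their half-edges, $O(1)$ of them appear or disappear per level.

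Store the threads in reversible balanced trees that count their edges in $R_{h+1}$ and in $R_{h+3}$. These trees let us test whether a level is critical. We also keep lists of the threads and tips that provide an edge for (L1) or (L2).

Finally, let $F_{h+2}$ be the minimum spanning tree of $U$ in which labels below, above and equal to $h+2$ have weights $0$, $1$ and $2$, respectively. This tree contains an edge of $D_{h+2}$ exactly when (I3) fails, and that edge serves in Step 2.

Suppose (I3) holds. Every edge of $R_{h+3}$ outside $F_{h+2}$ satisfies (L3). If there is no such edge, then all fundamental cycles in $U-D_{h+2}$ consist of edges of weight $0$, so no edge of $R_{h+3}$ satisfies (L3).

### 4.3 From Labels to Strands and Proof of Theorem 4.3

Let $h$ be a multiple of three. Within a thread of $U_h$, each maximal run of edges of $D_h$ is adjacent to one or two edges of $R_{h+1}$, by (I1). Assign the run to the one with the smaller identifier. The *segment* of $q\in R_{h+1}$ consists of $q$ and the runs assigned to it. The segments are paths that partition $R_h$.

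For $q\in R_i$, define a sequence of edges $\sigma_i(q)$ as follows.

- $\sigma_0(q)=(q)$.
- If $3\mid i$, then $\sigma_{i+1}(q)$ is the concatenation of the sequences $\sigma_i(q')$ along the segment of $q$.
- Otherwise, $\sigma_{i+1}(q)=\sigma_i(q)$.

Let $E_i$ be the set of all edges in the sequences $\sigma_i(q)$.

We claim that $\hat U_i$ is the subdivision of $U_i$ in which each edge $q$ is replaced by the path $\sigma_i(q)$, and that $\rho$ lies in no subdividing node. This follows by induction on $i$. If $3\mid i$, then $E_{i+1}=E_i$, and $U_i$ is the subdivision of $U_{i+1}$ given by the segments. Otherwise, contracting $q\in D_i$ in $U_i$ corresponds to contracting all of $\sigma_i(q)$ in $\hat U_i$.

For $3\nmid i$, let the strands of level $i$ be the paths $\sigma_i(q)$ with $q\in D_i$. The other levels have no strands. By (I2), the levels $i\equiv1\pmod 3$ are pendant. By (I3), the levels $i\equiv2\pmod 3$ are cyclic, since $F_i$ omits $D_i$. We have obtained a strand decomposition.

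Each bead comes from a joint inside a segment, or from the tip of an edge of $D_i$ with $i\equiv1\pmod 3$. The bead is a subset of that joint or tip, whose edges belong to the bead's strand. So for a query vertex $v$, we return the edges of all joints and tips that contain $v$.

It remains to find the beads that an update changes. Call an edge *dirty* if any of the following holds:

- it was inserted, deleted or relabeled;
- it is incident with a joint or tip that appeared or disappeared;
- one of its segments changed.

A changed joint or label affects $O(1)$ segments per level. We find them by searching the thread for the nearest edges of $R_{h+1}$. Hence there are $\tilde O(1)$ dirty edges, and we can list them.

By induction on $i$, a path $\sigma_i(q)$ without dirty edges is the same before and after the update. Whether a joint or tip of $U_i$ gives a bead depends only on the labels and segments of its edges $q$. The name of that bead is read from the ends of their paths $\sigma_i(q)$. So a bead can appear or disappear only at an end of a path $\sigma_i(q)$ that contains a dirty edge.

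A dirty edge lies in at most one such path per level. We find these paths by following segments upwards, and the end half-edges of any path by following segments downwards. We do this in both the old and the new state, keeping a second copy of the structure one update behind. This yields the $\tilde O(1)$ changed beads in $\tilde O(1)$ time. ∎

## 5 Minimum Cut Data Structure

An *instance of scale $k$* uses four independent samples. Put $K_1=4\gamma k\log N$.

| Sample | Rate | Use |
|---|---|---|
| $H$ | $\min\{1,\gamma\log N/k\}$ | the trees $T$ of Lemma 3.1 |
| $X$ | $1/(4k)$ | a strand decomposition of each $T+X$, with its trees $F=F_i$ |
| $X'$ | $1/(4K_1)$ | a strand decomposition of each $F+X'$ |
| *marked* edges | $1/k$ | choosing the cells |

When a tree changes, we pass on its insertions before its deletions, so the graphs $T+X$ and $F+X'$ stay connected. A pair $(T,F)$ is a *branch*, and there are $O(\log^3N)$ branches. An update of a sampled edge causes $\tilde O(1)$ changes in each branch. Other updates cause none.

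### 5.1 A Characterization by Bridges

**Lemma 5.1.** *Fix a time with $k\le\lambda<2k$. With probability at least $1/100$, some branch satisfies one of the following.*

1. *$S^*=F_e$ for a bridge $e$ of $F+X'$.*
2. *$S^*=F_e\triangle F_f$ for two bridges $e,f$ of $F+X'$, and $\partial_G(F_e)\cap\partial_G(F_f)$ contains a marked edge.*

*Proof.* If $S^*=Y\triangle Y'$ for sides $Y$ and $Y'$, then
$$|\partial_G(Y)\cap\partial_G(Y')|=\tfrac12\big(d_G(Y)+d_G(Y')-\lambda\big)\ge k/2,\tag{1}$$
and none of these common edges lies in $\partial_G(S^*)$. We now reveal the samples in order.

By Lemma 3.1, w.h.p. some tree $T$ has $d_T(S^*)\le2$. With probability at least $1/2$, the sample $X$ misses $\partial_G(S^*)$, so that $\partial_{T+X}(S^*)=\partial_T(S^*)$. If this is a single edge $e$, then $S^*=F_e$ for every spanning tree $F$ of $T+X$.

Otherwise $S^*=T_e\triangle T_f$. By (1), independently with probability at least $1-\exp(-1/8)$, the sample $X$ contains an edge of $\partial_G(T_e)\cap\partial_G(T_f)$. Then $e$ is not a bridge of $T+X$. Its strand is therefore cyclic, and one of the trees $F$ omits an edge $q$ of that strand.

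- If $q\in\{e,f\}$, then $F$ crosses $S^*$ exactly once.
- If not, let $Y$ be the interval between $e$ and $q$. In $T+X$, the sides $Y$ and $Y\triangle S^*$ have boundaries $\{e,q\}$ and $\{f,q\}$. Since $F$ omits $q$, these sides are $F_e$ and $F_f$.

In every case, $S^*$ is the symmetric difference of one or two fundamental sides of $F$, each with at most two boundary edges in $T+X$. By Lemma 3.3, w.h.p. each has at most $K_1$ boundary edges in $G$. With probability at least $1/2$, the sample $X'$ misses all of these edges. The corresponding tree edges are then bridges of $F+X'$.

If there are two sides, then by (1) a common boundary edge is marked with probability at least $1-\exp(-1/2)$. The product of the four constants exceeds $0.011$, which leaves room for the failure of the high-probability events. ∎

### 5.2 Blocks and Cells

Fix a branch. From now on, "strand" refers to the decomposition of $F+X'$. We keep the structure of Lemma 3.2 for $F$, with $K=4\gamma K_1\log N+1=\tilde O(k)$.

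Store each strand twice, once in each direction, as an AVL tree whose leaves are its beads. A node of such a tree is a *block*, and a root is a *top block*. We also use a block to denote the union of its beads. For a block $A$, we write:

- $p(A)$ for its number of beads;
- $A[t]$ for the union of its first $t$ beads;
- $\mathrm{pre}(A)$ for the union of the beads that precede $A$ in its tree.

Each block stores its boundary in $F+X'$. Lemma 3.2 therefore applies to intervals, and to sides formed from $O(1)$ intervals by set operations. A vertex lies in $O(\log^2N)$ blocks. We find them in $\tilde O(1)$ time by the query of Theorem 4.3, followed by a descent with membership tests.

A changed bead causes $O(1)$ splits and concatenations. We regard a block whose subtree changes as destroyed and replaced by a new block. Thus an update destroys and creates $\tilde O(1)$ blocks, and a surviving block keeps its entire subtree.

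**Lemma 5.2.** *W.h.p., at all times every block has at most $K-1$ boundary edges in $G$, of which $O(\log^2N)$ are marked.*

*Proof.* The tree $F$ is independent of $X'$, so the first bound follows from Lemmas 4.2 and 3.3. The blocks are independent of the marks, so the second follows from a Chernoff bound. ∎

Two blocks are *linked* if some marked edge of $G$ leaves both of them.

**Definition 5.3.** The *cells* are the following families of sides. Unless stated otherwise, $s$ and $t$ range over all positive prefix lengths.

- **(a)** For each block $A$: the sets $A[t]$.
- **(b)** For each block with left child $A$ and right child $B$: the sets $(A\setminus A[s])\cup B[t]$, where $0\le s<p(A)$.
- **(c)** For each two disjoint linked top blocks $P,Q$: the sets $P[s]\cup Q[t]$.
- **(d)** For each block $C$ with children $A,B$, in either order, and each top block $Q\subseteq B$ linked with $B$: the sets $(\mathrm{pre}(A)\cup A[s])\triangle Q[t]$.
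- **(e)** For each leaf block $C$ and each top block $Q\subsetneq C$ linked with $C$: the sets $(\mathrm{pre}(C)\cup C)\setminus Q[t]$.

A cell *involves* the at most four blocks mentioned in its definition. Cells of types (d) and (e) are *anchored* at $C$. Each of their sets has the form $\mathrm{pre}(C)\cup Y$ with $\emptyset\ne Y\subseteq C$.

By Lemma 5.2, each block is linked with $\tilde O(1)$ blocks. A cell of type (c), (d) or (e) is determined by its type and a linked pair. It involves only members of that pair and their parents and siblings. Hence each block is involved in $\tilde O(1)$ cells.

We can enumerate the cells that involve a given block in $\tilde O(k)$ time. We list the boundaries of the block, its sibling and its children, locate the ends of the marked edges, and test the conditions of Definition 5.3.

**Lemma 5.4.** *In a branch that satisfies the conclusion of Lemma 5.1, $S^*$ belongs to a cell.*

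*Proof.* By Lemma 4.2, $F_e=P[i]$ for a top block $P$ that is directed away from the degree-one end of its strand. If $S^*=F_e$, then $S^*$ lies in a cell of type (a).

Otherwise, write $F_f=Q[j]$ in the same way, and let $uv$ be the marked common boundary edge, with $u\in Q[j]$. By Lemma 4.2, up to exchanging $e$ and $f$, there are three cases.

*The strands are equal.* Then $S^*$ is an interval. If it is one bead, it lies in a cell of type (a). Otherwise it lies in the cell of type (b) at the lowest common ancestor of its first and last beads.

*The bodies are disjoint.* Then $v\in P[i]$, so $uv$ links $P$ and $Q$. Thus $S^*$ lies in a cell of type (c).

*$Q$ lies in a bead $Z$ of $P$.* Let $B$ be any block of the tree of $P$ that contains $Z$ and lies entirely inside or entirely outside $P[i]$. Since $u\in B$ and $uv$ leaves $P[i]$, we have $v\notin B$. So $uv$ links $B$ and $Q$.

If $Z$ is not the $i$-th bead of $P$, let $C$ be the lowest common ancestor of these two beads, and let $B$ be its child containing $Z$. Then $S^*$ lies in a cell of type (d). If $Z$ is the $i$-th bead, take $B=C=Z$. We have $Q\ne C$, because their boundaries in $F+X'$ lie in different strands. So $S^*$ lies in a cell of type (e). ∎

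### 5.3 The Minimum of One Cell

Every cell can be written as
$$S(i,j)=S_0\cup S'_i\cup S''_j .$$
Here $(S'_i)$ and $(S''_j)$ are strictly increasing chains, and $S_0$ and the largest sets of the two chains are pairwise disjoint. Each chain consists of prefixes of an involved block, or of their complements in that block, or of the empty set alone.

The indicator $\chi_u(i,j)$ of $u\in S(i,j)$ is thus a constant, or $[i\ge x]$, or $[j\ge y]$, for some $x$ or $y$. An edge $uv$ contributes
$$\chi_u+\chi_v-2\chi_u\chi_v\tag{2}$$
to the size of the cut. An edge update therefore amounts to $O(1)$ operations of the following lemma.

**Lemma 5.5.** *Let $a$ and $b$ be integer arrays, let $\Pi$ be a multiset of index pairs, and let*
$$\Phi(i,j)=a(i)+b(j)-|\{(x,y)\in\Pi:x\le i,\ y\le j\}|.$$
*There is a data structure that maintains the minimum of $\Phi$, and a minimizer that is largest in both coordinates. In $\tilde O(1)$ worst-case time it can add $\pm1$ to a suffix of $a$ or $b$, or insert or delete a point of $\Pi$. For $\Pi=\emptyset$, it is initialized from the stored arrays in $\tilde O(1)$ time.*

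*Proof.* Let $\alpha=\min a$, and define capacities $c(i)=a(i)-\alpha$. For $I\subseteq\Pi$, put
$$s_I(i)=c(i)-|\{(x,y)\in I:x\le i\}|.$$
The sets $I$ with $s_I\ge0$ are the independent sets of a laminar matroid. Give the point $(x,y)$ weight $y$, with ties broken in a fixed way, and let $I$ be the minimum-weight basis. Let $\Pi_j$ and $I_j$ consist of the points of $\Pi$ and $I$ with $y\le j$. By the greedy algorithm, $I_j$ is a maximal independent subset of $\Pi_j$.

With $g(j)=b(j)-|\Pi_j\setminus I|$, we have
$$\Phi(i,j)=\alpha+g(j)+s_{I_j}(i)+|\{(x,y)\in\Pi_j\setminus I:x>i\}|.$$
The last two terms are nonnegative. Let $i_j$ be the last zero of $s_{I_j}$, which exists because $\min c=0$. Both terms vanish at $i_j$, since a point of $\Pi_j\setminus I$ with $x>i_j$ could be added to $I_j$.

So column $j$ has minimum $\alpha+g(j)$, attained last at $i_j$. Also, $i_j$ is nondecreasing in $j$. The required minimizer is therefore $(i_j,j)$, where $j$ is the last minimizer of $g$.

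We store the arrays $a$, $s_I$ and $g$. We also store $I$ and $\Pi\setminus I$ in search trees ordered by $x$, with the minimum and maximum weight of each subtree. The index $i_j$ is the last zero of $s_I$ that precedes the $x$-coordinates of all points of $I\setminus I_j$. It is found in $\tilde O(1)$ time.

The basis is maintained by the usual exchange rules.

- *Insertion.* Add the new point to $I$. If $s_I$ becomes negative, first at $i$, then the unique circuit consists of the points of $I$ with $x\le i$. Remove its heaviest point from $I$.
- *Deletion.* If the deleted point was in $I$, add the lightest point of $\Pi\setminus I$ that lies beyond the last zero of $s_I$, if there is one.

Lowering the capacities of a suffix by one has the same effect as inserting a point of weight $-\infty$, provided that they stay nonnegative. Raising them has the same effect as deleting such a point. If $s_I$ then has no zero, every point is eligible in the deletion rule.

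A suffix update of $a$ changes $\alpha$ by at most one. It thus amounts to at most two such capacity changes, one of them on the whole array. Performing the increase first keeps the capacities nonnegative. In total, each operation moves $O(1)$ points and performs $O(1)$ range additions. ∎

### 5.4 The Data Structure of a Branch

The stored values refer to a *working graph* $G'$. It equals $G$ between updates, and may lack some edges during an update. Write $d=d_{G'}$. Linkedness always refers to $G$.

For $\emptyset\ne Y\subseteq C$, the *key relative to $C$* of the set $\mathrm{pre}(C)\cup Y$ is
$$\big(d(\mathrm{pre}(C)\cup Y)-d(\mathrm{pre}(C)),\ -|Y|,\ \min Y\big).$$

**Definition 5.6.** The minimum cut data structure of a branch stores the following.

1. For each block $A$: the array of values $d(A[t])$, the number $\delta(A)=d(\mathrm{pre}(A)\cup A)-d(\mathrm{pre}(A))$, and the list of cells that involve $A$.
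2. For each cell: the structure of Lemma 5.5 for $\Phi(i,j)=d(S(i,j))$. If the cell is anchored at $C$, we subtract $d(\mathrm{pre}(C))$ from $\Phi$.
3. For each block $C$: the smallest key relative to $C$, denoted $\mathrm{best}(C)$, among the sets in cells anchored at $C$ or its descendants. It is $\infty$ if there are none.
4. A priority queue with the smallest key of each unanchored cell, and with $\mathrm{best}(P)$ for each top block $P$.

Each stored key is accompanied by a cell and indices that attain it.

The smallest key in a cell is attained by the largest minimizer of $\Phi$. It is therefore available in $\tilde O(1)$ time, by Lemmas 5.5 and 3.2.

If $C$ has left child $A$ and right child $B$, then $\mathrm{best}(C)$ is the minimum of three values: the best key of a cell anchored at $C$, the key $\mathrm{best}(A)$, and the image of $\mathrm{best}(B)$ under
$$(x_1,x_2,x_3)\mapsto\big(x_1+\delta(A),\ x_2-|A|,\ \min\{x_3,\min A\}\big).$$
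This is correct because the map converts keys relative to $B$ into keys relative to $C$, and is lexicographically nondecreasing.

For a top block, relative keys are ordinary keys. So the minimum of the priority queue is the smallest key of a side in any cell.

## 6 Initialization and Update Algorithms

Initially $G$ has no edges. Only cells of types (a) and (b) exist, and all stored cut sizes are zero. Building the arrays bottom-up by concatenation initializes an instance in $\tilde O(n)$ time. In Sections 6.1 and 6.2 we assume that the high-probability guarantees of Theorem 2.1, Lemma 3.2 and Lemma 5.2 hold.

### 6.1 Updating the Working Graph

**Lemma 6.1.** *With the blocks and cells fixed, an edge $uv$ can be inserted into or deleted from $G'$ in $\tilde O(1)$ time.*

*Proof.* Suppose a block $C$ contains neither $u$ nor $v$. Then $uv$ leaves no subset $Y$ of $C$, and it leaves $\mathrm{pre}(C)\cup Y$ exactly when it leaves $\mathrm{pre}(C)$. So items 1 and 2 of Definition 5.6 change only for blocks that contain $u$ or $v$, and for cells that involve such blocks. There are $\tilde O(1)$ of these.

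We locate $u$ and $v$ in each of them by membership tests. Each block needs $O(1)$ range additions and an adjustment of $\delta$. By (2), each cell needs $O(1)$ operations of Lemma 5.5.

The anchor of an affected cell contains $u$ or $v$, and so do its ancestors. We recompute $\mathrm{best}$ bottom-up at the blocks that contain $u$ or $v$, and then update the priority queue. ∎

### 6.2 Updating the Blocks and Cells

Call a set $Z$ *isolated* if $d(Z)=0$. In that case, every set $Y$ satisfies
$$d(Y)=d(Y\cap Z)+d(Y\setminus Z)\qquad\text{and}\qquad d(Y\triangle Z)=d(Y).\tag{3}$$

We keep two copies of the trees, strands, blocks and sketches. During an update, one copy is advanced before the other, so both the old and the new state can be queried.

**Algorithm 2: Insert or delete an edge $z$ of $G$, in one branch.**

1. Apply the update to both sketches, and to $G'$ by Lemma 6.1. If $z$ belongs to none of the four samples, stop.
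2. Compute the new trees, strands and blocks. Call a block *affected* if it is destroyed or created, is a child of such a block, or contains an end of $z$.
3. Enumerate the cells of the new state that involve an affected block. Call them *fresh*.
4. Let $J$ be the set of edges of $G$ that leave an affected block or a block involved in a fresh cell. Delete $J$ from $G'$ by Lemma 6.1, using the old state.
5. Discard the destroyed blocks and all old cells that involve an affected block. Switch to the new state, and initialize the created blocks and the fresh cells.
6. Recompute $\mathrm{best}$ at the created blocks, at the surviving anchors of discarded or fresh cells, and at their ancestors. Update the priority queue.
7. Reinsert $J$ into $G'$ by Lemma 6.1.

**Lemma 6.2.** *Algorithm 2 maintains the data structure of Definition 5.6. It takes $\tilde O(k)$ time if $z$ belongs to one of the four samples, and $\tilde O(1)$ time otherwise.*

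*Proof.* If $z$ is not sampled, the blocks and cells do not change, and Lemma 6.1 applies. So let $z$ be sampled.

The existence of a cell depends on the existence of its blocks, on which of them are top blocks, and on which are linked. None of this changes for unaffected blocks. Thus Step 5 produces the correct collection of cells. After Step 4, every affected block and every block involved in a fresh cell is isolated.

*Retained values.* The arrays of surviving blocks and the retained unanchored cells refer to unchanged vertex sets. Now consider a surviving block $C$, and let $M$ be its highest surviving ancestor, possibly $C$ itself. If $M$ is a top block in both states, then $\mathrm{pre}(C)$ is unchanged.

Otherwise $M$ is a child of a destroyed or created block, so it is isolated. The set $Z=\mathrm{pre}(C)\cap M$ is the same in both states. By (3), for every $Y\subseteq C$ and in both states,
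$$d(\mathrm{pre}(C)\cup Y)-d(\mathrm{pre}(C))=d(Z\cup Y)-d(Z).$$
Hence $\delta(C)$ and the retained cells anchored at $C$ remain correct. The values $\mathrm{best}$ can then change only where Step 6 recomputes them.

*New values.* A created block is isolated, so its value $\delta$ is zero. If it is a leaf, its array is zero. Otherwise its children are isolated too, and by (3) its array is the concatenation of theirs.

All blocks involved in a fresh cell are isolated. By (3), the functions $\Phi$ of types (a) to (e) are, respectively,
$$d(A[t]),\quad d(A[s])+d(B[t]),\quad d(P[s])+d(Q[t]),\quad d(A[s])+d(Q[t]),\quad d(Q[t]).$$
So we initialize Lemma 5.5 with $\Pi=\emptyset$ and with copies of stored arrays, trimmed and reversed as needed. Each created block and fresh cell takes $\tilde O(1)$ time.

*Running time.* There are $\tilde O(1)$ affected blocks, discarded cells and fresh cells. By Lemma 5.2, every old or new block has at most $K$ boundary edges after the update. So Step 3 and the listing of $J$ take $\tilde O(k)$ time, and $|J|=\tilde O(k)$. The deletions and insertions in Steps 4 and 7 then take $\tilde O(k)$ time. The $\tilde O(1)$ edge replacements in $F$ cost $\tilde O(k)$ time by Lemma 3.2. ∎

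### 6.3 Reporting the Minimum Cut and Proof of Theorem 1.1

For each power of two $k\le N$, we run $\Theta(\log N)$ independent instances. We also maintain a spanning forest of $G$. If $G$ is disconnected, then $\lambda=0$ and $S^*$ is the complement of the component of $\rho$, and the forest answers all queries.

**Worst-case time.** An edge belongs to one of the samples of a given instance with probability $O(\log N/k)$. Let $c_t$ be the time bound of Lemma 6.2 for the $t$-th update, summed over the branches of this instance. Then $\mathbb E[c_t]\le\mu$ for every $t$, where $\mu=\tilde O(1)$.

Following [BFH19], each instance keeps a queue of pending updates. At each update it runs for at most $\beta=400\mu(\log_2N+2)$ steps. We call it *ready* if it has finished all updates received so far.

Suppose an instance is not ready after update $t$, and let $s$ be the number of updates since it was last ready. The last $s$ bounds $c_{t'}$ then sum to more than $s\beta$. Taking $s\le2^j<2s$, the last $\min\{2^j,t\}$ bounds sum to more than $2^{j-1}\beta$. For a fixed $j$, Markov's inequality bounds the probability of this event by $2\mu/\beta$. The union over all $j$ has probability at most $1/200$.

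**Correctness.** By a union bound, w.h.p. the guarantees assumed in Sections 6.1 and 6.2 hold in all instances at all times. After each update, we output the smallest key in the priority queues of the ready instances. Every such key is the true key of a side of the current graph.

Consider the scale with $k\le\lambda<2k$. For each of its instances, with probability at least $1/100-1/200$ the conclusion of Lemma 5.1 holds and none of the above sums is too large. The instances are independent, so w.h.p. this happens for at least one of them. That instance is ready, and by Lemma 5.4 it has $S^*$ in a cell. The output is therefore the key of $S^*$, whose first coordinate is $\lambda$. A union bound covers all times.

For queries about the cut, we use an instance of this scale that attains the smallest key. It represents $S^*$ as the symmetric difference of at most two intervals, so $d_F(S^*)\le4$. Lemma 3.2 tests membership in $\tilde O(1)$ time, and lists $\partial_G(S^*)$ in $\tilde O(k)=\tilde O(\lambda)$ time. We output these edges in order of their identifiers.

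**Adaptive adversaries.** Every correct output is determined by the updates so far. Fix the adversary's coins, and consider the sequence it generates when it receives only correct outputs. This sequence is independent of our coins, so w.h.p. the algorithm is correct on all of it. In that event, the actual interaction follows exactly this sequence. ∎

**Remark 6.3.** Theorem 2.1 is needed only for the worst-case bound. With the deterministic minimum spanning forest algorithm of [HLT01] and no queues, the same construction has polylogarithmic amortized update time.

## A Proofs for Section 3

**Proof of Lemma 3.1.** Add a fixed path of dummy edges on $V$ to $H$. The *load* of an edge is the number of earlier trees that contain it. For $j=1,\dots,\tau$, let the $j$-th tree be the minimum spanning tree in which real edges are lighter than dummy edges, and further comparisons use load and then identifier.

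Suppose an edge $z$ is deleted. By induction on $j$, no other edge has a smaller load than before. Indeed, an edge of the $j$-th tree whose load is unchanged stays in that tree, because no competing weight has decreased. An edge whose load has increased can lose at most one by leaving the tree.

The total load of $j$ trees is fixed, so at most $j$ other edges change their load. Insertion is the reverse process. An update thus takes $O(\tau^2)$ operations of Theorem 2.1.

Now let $k\le\lambda<2k$. By Theorem 2.2, or trivially if $H=G$, the edge connectivity $\lambda_H$ of $H$ satisfies $1\le\lambda_H=O(\log N)$, and $d_H(S^*)\le\frac{11}9\lambda_H$. In particular, no dummy edge is used. We choose $\tau=\Theta(\log^2N)$ large enough that $\tau\ge200\lambda_H\ln N$.

Apply Theorem 2.3 to $H$ with every edge doubled. It shows that for any nonnegative weights, some spanning tree has at most a $2/\lambda_H$ fraction of the total weight. Each greedy tree is minimum for the weights $1.1^{\mathrm{load}}$, so it multiplies their sum by at most $1+0.2/\lambda_H$. Every final load is therefore at most
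$$\frac{\ln N+0.2\,\tau/\lambda_H}{\ln1.1}\le\frac{2.2\,\tau}{\lambda_H}.$$
On average, a tree crosses $S^*$ at most $2.2\cdot\frac{11}9<3$ times. ∎

**Proof of Lemma 3.2.** Store an Euler tour of $F$ in a balanced tree, with one designated occurrence of each vertex. A side with $d_F(Y)=O(1)$ is a union of $O(1)$ ranges of the tour. Subtree counts and minima give item 1.

For item 2, use tables with $O(\log N)$ rows and $2K$ columns. Each edge of $G$ chooses a random column in every row. In the table of a vertex, each entry is the XOR of the identifiers of the incident edges that chose it. Each node of the balanced tree stores the XOR of the tables below it, as a dictionary of nonzero entries. An update of $G$ changes $\tilde O(1)$ entries. A tree replacement recomputes $O(\log N)$ tables.

In the XOR of the tables over $Y$, only edges of $\partial_G(Y)$ remain. If there are at most $K$ of them, each is alone in its entry of a given row with probability at least $1/2$. So w.h.p. each is alone in some row. We test every entry to see whether it is the identifier of an edge leaving $Y$.

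As long as all answers are correct, they reveal nothing about the chosen columns. A union bound therefore covers all queries. ∎

**Proof of Lemma 3.3.** Fix $T$. At most $n^2$ sides have $d_T(Y)\le2$. If such a side has $d_G(Y)>\gamma\log N/p$, then by a Chernoff bound w.h.p. $d_X(Y)>2$. Take a union bound. ∎

## B A Lower Bound for Weighted Graphs

A polynomial conditional lower bound for the weighted problem is due to Nanongkai and Saranurak; see [GHT18]. The following reduction gives a bound that is almost linear in both the number of edges and the largest weight.

In *Orthogonal Vectors*, we are given two sets of $\nu$ vectors in $\{0,1\}^D$, here with $D=\lceil\log^2\nu\rceil$. We must decide whether a vector of the first set is orthogonal to a vector of the second. An $O(\nu^{2-\eta})$-time algorithm with $\eta>0$ would refute the Strong Exponential Time Hypothesis [Wil05].

**Theorem B.1.** *Consider $n$-vertex graphs with $O(n\log^2n)$ edges and integer weights $O(n\log^2n)$. Suppose that their minimum cut value can be maintained with polynomial preprocessing time and $O(n^{1-\varepsilon})$ amortized update time, for some $\varepsilon>0$. Then Orthogonal Vectors can be solved in $O(\nu^{2-\eta})$ time for some $\eta>0$.*

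*Proof.* Take $r$ vectors $a_1,\dots,a_r$ of the first set. Put $a_0=0$ and $w=(r+1)D+1$. Create a path $v_0,\dots,v_r$ in which the edge $v_{i-1}v_i$ has weight $w+\|a_i\|_1$.

For each coordinate $c$, add vertices $x_c$ and $y_c$. If $a_i[c]-a_{i-1}[c]=1$, join $v_{i-1}$ to $x_c$ by a unit edge. If the difference is $-1$, join $v_{i-1}$ to $y_c$ instead. The numbers of unit edges from $\{v_0,\dots,v_{i-1}\}$ to $x_c$ and to $y_c$ then differ by $a_i[c]$.

Given a vector $b$ of the second set, place heavy edges of weight $2w$ as follows. If $b[c]=1$, join $x_c$ to $v_r$ and $y_c$ to $v_0$. Otherwise, join $x_c$ to $v_0$ and $y_c$ to $v_r$. Passing from one vector $b$ to the next takes $O(D)$ updates.

Consider the cut that contains the path edge $v_{i-1}v_i$, no other path edge, and no heavy edge. The unit edges of coordinate $c$ contribute $(2b[c]-1)a_i[c]$ to it, plus a term independent of $i$. Its weight is therefore
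$$w+\kappa(b)+2\langle a_i,b\rangle,$$
where $\kappa(b)$ is independent of $i$ and computable in $O(D)$ time. This weight is at most $w+D+rD<2w$.

Every other cut contains a heavy edge or two path edges, and so has weight at least $2w$. Hence the minimum cut value determines $\min_i\langle a_i,b\rangle$.

Let the preprocessing time be $O(n^q)$ with $q\ge1$. Split the first set into groups of $r=\lceil\nu^{1/(2q)}\rceil$ vectors, and run the construction for each group. Then $n=\Theta(r)$ and $D=O(\log^2n)$, as required. The total time is
$$\tilde O\big((\nu/r)(r^q+\nu r^{1-\varepsilon})\big)=\tilde O\big(\nu^{3/2}+\nu^{2-\varepsilon/(2q)}\big).\qquad∎$$
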